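\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathpazo,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\rH}{\mathrm H}
\newcommand{\rN}{\mathrm N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cc}{\mathbf c}
\newcommand{\vv}{\mathbf v}
\newcommand{\ar}{\mathfrak a}
\newcommand{\ve}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\JH}{JH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
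\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{Mumford curves with trivial Ceresa cycle are hyperelliptic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an old question whether a curve whose Ceresa cycle is rationally equivalent to zero must be hyperelliptic. We prove that this holds for every curve with totally degenerate reduction at some place, in every genus and every characteristic. The proof combines a multiplicative refinement of the tropical Abel--Jacobi map with a rigidity theorem for analytic curves in a torus.

Along the way, we show that a tropical curve has vanishing Ceresa class exactly when it is hyperelliptic. This answers a question of Corey--Ellenberg--Li and Amini--Corey--Monin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq 2$ over an algebraically closed field, with Jacobian $J$. A class $\xi\in\Pic^1(X)$ defines an embedding $p\mapsto [p]-\xi$ of $X$ in $J$. Write $X_\xi$ for its image and $X_\xi^-$ for the negative of this image. The \emph{Ceresa cycle} is
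\[
[X_\xi]-[X_\xi^-]\ \in\ \CH_1(J),
\]
where the Chow group has integer coefficients. If $2\xi$ is a $g^1_2$, the two curves coincide and the cycle is zero. Ceresa \cite{Cer} proved that for a very general complex curve of genus at least $3$, it is not even algebraically equivalent to zero.

Is the hyperelliptic case the only one in which the cycle vanishes? This question goes back to Clemens, see \cite[\S1.3]{SS} and \cite[\S7.2]{ACM}. With rational coefficients the answer is negative, since there are nonhyperelliptic curves, and even families of them, with torsion Ceresa cycle \cite{LS,QZ}. The results of \cite{GZ,KT} control the positive-dimensional families of such curves in characteristic zero, but they leave isolated curves aside. The shadow method \cite{ELS} and the semistable method \cite{SS} give criteria for nonvanishing that can be checked on a given curve.

The aim of this paper is to answer the question for all Mumford curves. We say that $X$ has \emph{totally degenerate reduction} for a non-archimedean absolute value if all the components of its stable reduction are rational.

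\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective curve of genus $g\geq2$ over an algebraically closed field of any characteristic. Suppose that $X$ has totally degenerate reduction for some non-archimedean absolute value. Then, for $\xi\in\Pic^1(X)$,
\[
[X_\xi]=[X_\xi^-]\ \text{ in }\CH_1(J)\qquad\Longleftrightarrow\qquad X\text{ is hyperelliptic and }2\xi\text{ is its }g^1_2 .
\]
\end{theorem}

There is no restriction on the dual graph, on the depth of the degeneration, or on the residue characteristic. For a curve over a global field, one totally degenerate place is enough. Shimura curves and Drinfeld modular curves have such a place \cite{BC,GR}, so we get the following.

\begin{corollary}
Let $X$ be a Shimura curve $X_0^D(N)$ with $D>1$, a Drinfeld modular curve, or a quotient of one of these. If $g\geq3$ and $X$ is not hyperelliptic, then $[X_\xi]\neq[X_\xi^-]$ in $\CH_1(J)$ for every $\xi$.
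\end{corollary}

\medskip

The proof has three parts. The first is tropical. Amini, Corey and Monin \cite{ACM} attach to a tropical curve $\Gamma$ with a point $\flat$ a Ceresa class $\vv_\flat(\Gamma)$ in the intermediate Jacobian $\JH_{2,1}$ of its Jacobian, and an unpointed class $\overline\vv(\Gamma)$ in a quotient of it. They ask whether either class can vanish for a nonhyperelliptic curve \cite[Question~7.2]{ACM}. The same question closes \cite{CEL}, where the complete graph $K_4$ is treated. These classes do not change when separating edges are contracted.

\begin{theorem}\label{thm:trop}
Let $\Gamma$ be a tropical curve of genus $g\geq2$ without separating edges. Then $\overline\vv(\Gamma)=0$ if and only if $\Gamma$ is hyperelliptic. Moreover, $\vv_\flat(\Gamma)=0$ if and only if $\Gamma$ is hyperelliptic and its involution fixes $\flat$.
\end{theorem}

The obstructions of \cite{Zha,CL,Rit} treat the edge lengths as independent variables. Here they are arbitrary. We express the class through the areas enclosed by cycles of $\Gamma$, which are iterated integrals in the sense of Cheng and Katz \cite{CK}. The pointed statement is closely related to a conjecture in their paper. If the class vanishes, these areas are half-integers. The maximum principle shows that enough of them are smaller than $1/2$, and hence zero.

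Theorem~\ref{thm:trop} cannot give Theorem~\ref{thm:main} by itself, because many nonhyperelliptic Mumford curves have a hyperelliptic skeleton. The second part of the proof lifts the tropical class from $\R$ to $K^\times$, where $K$ is the complete ground field. To each edge of the skeleton of a curve in $J$ we attach a symbol, and we prove that the homology class of the resulting cycle of symbols depends only on the rational equivalence class of the curve (Theorem~\ref{thm:invariance}). Over $p$-adic fields, multiplicative Abel--Jacobi maps were constructed from \'etale cohomology by Raskind and Xarles \cite{RX}, see also \cite{BeR}. Our construction is explicit and works in every characteristic. It uses the symbol of Contou-Carr\`ere \cite{CC}, in the analytic form that P\'al \cite{Pal} introduced for $K_2$ of Mumford curves.

Together, the first two parts show that $X_\xi$ and $X_\xi^-$ have the same tropicalization and the same symbol on every edge. The third part is a contraction argument, based on Weil reciprocity, which shows that two such curves are equal.

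The question of Clemens remains open for curves with no totally degenerate place, see \S\ref{sec:further}. In Appendix~\ref{app}, which is independent of the rest, we prove the formula for the Johnson homomorphism conjectured in \cite{ACM}, up to an ambiguity that is present in its statement.

\section{Preliminaries on tropical curves}\label{sec:prelim}

\subsection{Tori and moments}\label{sec:tori}
Let $V$ be a real vector space with two lattices: $\Lambda$, the periods, and $L$, the integral structure. The monodromy operator of the torus $V/\Lambda$ is
\[
\rN\colon\wedge^2V\otimes V\to V\otimes\wedge^2V,\qquad (\lambda\wedge\mu)\otimes b\mapsto\lambda\otimes(\mu\wedge b)-\mu\otimes(\lambda\wedge b).
\]
It is bijective, since it is the raising operator from weight $-1$ to weight $1$ in the $\mathfrak{sl}_2$-module $\wedge^3(V\otimes\R^2)$. The intermediate Jacobian is
\[
\JH_{2,1}=(\Lambda\otimes\wedge^2V)\big/\rN(\wedge^2\Lambda\otimes L),
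\]
see \cite[\S4]{ACM}.

Let $P=L\times\wedge^2V$, with $\lambda\in\Lambda$ acting by $\lambda\cdot(b,m)=(b,m+\lambda\wedge b)$. We view $P$ as a local system on $V/\Lambda$. The exact sequence $0\to\wedge^2V\to P\to L\to0$ gives
\begin{equation}\label{eq:LES}
\wedge^2\Lambda\otimes L\longrightarrow\Lambda\otimes\wedge^2V\xrightarrow{\ j\ }\rH_1(V/\Lambda,P).
\end{equation}
The first map is $\rN$, as one sees by taking the boundary of the parallelogram spanned by $\lambda$ and $\mu$ with coefficient $(b,0)$. Thus $j$ embeds $\JH_{2,1}$ in $\rH_1(V/\Lambda,P)$.

\subsection{Abel--Jacobi maps}
Let $\Gamma$ be a connected metric graph of genus $g\geq1$, with edge lengths $\ell(e)$. Set $\Lambda=\rH_1(\Gamma,\Z)$, $V=\Lambda\otimes\R$ and $L=\Hom(\Lambda,\Z)$. The inner product $Q(\lambda,\mu)=\sum_e\ell(e)\lambda(e)\mu(e)$ identifies $L$ with a lattice in $V$. An oriented edge $e$ defines $b_e\in L$ by $b_e(\lambda)=\lambda(e)$.

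An \emph{Abel--Jacobi map} is a continuous map $x\colon\Gamma\to V/\Lambda$ with derivative $b_e$ along each edge $e$. Equivalently, $x$ is affine on the edges, is harmonic, and induces the identity on $\rH_1$. It is unique up to translation, and it contracts the separating edges. If there are none, it is injective \cite{BF}. We also write $x$ for its lift to $V$ along a path.

The \emph{moment} $x\wedge b_e$ is constant along a lift of $e$. By harmonicity, $\sum_e x(e)\otimes(b_e,x\wedge b_e)$ is a cycle with coefficients in $P$. Denote its class by $\cc(x)\in\rH_1(V/\Lambda,P)$. We define $\cc(-x)$ in the same way from the map $-x$.

\subsection{The Ceresa class}
Choose a spanning tree. The edges $\ve$ outside it give a basis $(a_\ve)$ of $\Lambda$, with dual basis $(b_\ve)$. Cut each $\ve$ at an interior point, and lift the resulting tree $S$ to $V$. The two new leaves coming from $\ve$ are sent to points $y_\ve$ and $z_\ve=y_\ve+a_\ve$. Set
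\begin{equation}\label{eq:v}
\vv(x)=\sum_\ve a_\ve\otimes\big(b_\ve\wedge(y_\ve+z_\ve)\big).
\end{equation}
If $x(\flat)=0$, this represents $\vv_\flat(\Gamma)$, by \cite[Thm.~6.4]{ACM} and its proof. Translating $x$ by $w$ adds $2\omega\wedge w$, where $\omega=\sum a_\ve\otimes b_\ve$. The unpointed class is the image of $\vv(x)$ modulo $\omega\wedge V$. So $\overline\vv(\Gamma)=0$ if and only if $\vv(x)=0$ in $\JH_{2,1}$ for some Abel--Jacobi map $x$.

\begin{lemma}\label{lem:cv}
We have $\cc(x)-\cc(-x)=-j(\vv(x))$.
\end{lemma}

\begin{proof}
Coning $S$ to the origin shows that $\cc(x)$ is represented by
\[
\sum_\ve[0,z_\ve]\otimes(b_\ve,z_\ve\wedge b_\ve)-\sum_\ve[0,y_\ve]\otimes(b_\ve,y_\ve\wedge b_\ve).
\]
After translating the terms of the second sum by $a_\ve$, this becomes homologous to $\sum[0,a_\ve]\otimes(b_\ve,z_\ve\wedge b_\ve)$. For $-x$ we get $\sum[0,-a_\ve]\otimes(-b_\ve,z_\ve\wedge b_\ve)$, which after translation is $\sum[0,a_\ve]\otimes(b_\ve,-y_\ve\wedge b_\ve)$. Now subtract.
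\end{proof}

\section{Tropical curves with vanishing Ceresa class}\label{sec:trop}

In this section, we prove Theorem~\ref{thm:trop}. The graph $\Gamma$ has no separating edges.

\subsection{Areas}
Let $\gamma$ be a closed path in $\Gamma$ with class $\lambda\in\Lambda$, lifted to a path in $V$ that starts at $x_0$. Define
\[
\ar(\gamma)=\int_\gamma x\wedge dx+x_0\wedge\lambda\ \in\ \wedge^2V.
\]
A change of lift, or a free homotopy of $\gamma$, changes $\ar(\gamma)$ by an element of $2\Lambda\wedge\lambda$. For two loops at the same base point, lifted from the same $x_0$, we have
\begin{equation}\label{eq:product}
\ar(\gamma\gamma')=\ar(\gamma)+\ar(\gamma')+\lambda\wedge\lambda'.
\end{equation}
We call $x$ \emph{integral} if $\ar(\gamma)\in\wedge^2\Lambda$ for all $\gamma$. By \eqref{eq:product}, it is enough to check this on generators of the fundamental group.

\begin{proposition}\label{prop:integral}
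We have $\vv(x)=0$ in $\JH_{2,1}$ if and only if $x$ is integral.
\end{proposition}

\begin{proof}
Let $\gamma_\ve$ be the path from $y_\ve$ to $z_\ve$ in $S$, so that $\ar(\gamma_\ve)=\int_{\gamma_\ve}x\wedge dx+y_\ve\wedge z_\ve$. Since $\rN$ is injective and $(b_\ve)$ is a basis of $L$, it suffices to show that
\[
\vv(x)=\rN\Big(\sum_\ve\ar(\gamma_\ve)\otimes b_\ve\Big).
\]
Apply a linear form $\varphi$ to the first tensor factor of the right side, and put $f=\varphi(x)$. We obtain
\[
\sum_\ve\int_{\gamma_\ve}(f\,dx-x\,df)\wedge b_\ve+\sum_\ve\big(\varphi(y_\ve)z_\ve-\varphi(z_\ve)y_\ve\big)\wedge b_\ve .
\]
We have $\sum_\ve a_\ve(e)b_\ve=b_e$, and $dx\wedge b_e=0$ along $e$. So the first sum equals $-\sum_{e}(x\wedge b_e)\int_e df$, taken over the edges of $S$. The moments are balanced at the interior vertices of $S$. Summation by parts therefore turns it into $-\sum_\ve(\varphi(z_\ve)z_\ve-\varphi(y_\ve)y_\ve)\wedge b_\ve$. The total is $\sum_\ve\varphi(a_\ve)\,b_\ve\wedge(y_\ve+z_\ve)$, which agrees with \eqref{eq:v}.
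\end{proof}

\subsection{Integral areas vanish}
The next statement is the key point of this section.

\begin{proposition}\label{prop:small}
If $x$ is integral, then $\ar(\gamma)\wedge\lambda=0$ for every simple cycle $\gamma$ with class $\lambda$.
\end{proposition}

\begin{proof}
The forms $b_e$, for $e$ not on $\gamma$, span the annihilator of $\lambda$. So we must show that $\ar(\gamma)(b_{e_1},b_{e_2})=0$ for any two distinct edges $e_1,e_2$ and any cycle $\gamma$ that avoids them.

The multivalued function $b_{e_i}(x)$ has a single-valued branch on the complement of the interior of $e_i$. Extend this branch affinely across $e_i$, and call the result $u_i\colon\Gamma\to\R$. Then $u_i$ is harmonic away from the endpoints of $e_i$. Its increment along $e_k$ is $Y_{ik}-\delta_{ik}$, where $Y_{ik}=\ell(e_k)Q(b_{e_i},b_{e_k})$. Since $b_e$ is the orthogonal projection of the chain $e/\ell(e)$ to $V$, and is nonzero, we have $0<Y_{ii}\leq1$.

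\emph{Step 1: the image of $(u_1,u_2)\colon\Gamma\to\R^2$ lies in a convex set of area less than $1/2$.}
By the maximum principle, $u_i$ takes its extreme values at the endpoints of $e_i$. So its range has length $d_i=1-Y_{ii}<1$. Also, the image of $\Gamma$ lies in the convex hull $C$ of the images of the four endpoints. These four points lie on the four sides of a $d_1\times d_2$ rectangle. Hence $C$ is a quadrilateral, possibly degenerate, whose diagonals are the images of $e_1$ and $e_2$. Its area is $\frac12|d_1d_2-Y_{12}Y_{21}|$. We have $|Y_{12}|\leq d_1$, $|Y_{21}|\leq d_2$ and $Y_{12}Y_{21}\geq0$, so this area is at most $\frac12d_1d_2<\frac12$.

\emph{Step 2: monotone walks.}
Put $I(\pi)=\int_\pi u_2\,du_1$ for a $1$-chain $\pi$. If a closed path $\gamma$ avoids $e_1$ and its class has coefficient zero on $e_2$, then
\begin{equation}\label{eq:aI}
\ar(\gamma)(b_{e_1},b_{e_2})=-2I(\gamma).
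\end{equation}
Indeed, the left side equals $2\int_\gamma u_1\,d(b_{e_2}(x))$, and $d(b_{e_2}(x))-du_2$ is supported on $e_2$. We may assume that $u_1$ is not constant. Let $s$ and $t$ be the endpoints of $e_1$ at which it is minimal and maximal.

Let $G$ be the graph obtained by deleting $e_1$, and also deleting $e_2$ if $Y_{12}=0$. It is connected, because $b_{e_1}=\pm b_{e_2}$ when $\{e_1,e_2\}$ is a cut. The function $u_1$ is harmonic on $G$ away from $s$ and $t$. Call a walk in $G$ \emph{monotone} if $u_1$ is weakly increasing along it. By the maximum principle, each vertex $v$ has a monotone walk $\alpha_v$ from $s$ to $v$ and a monotone walk $\beta_v$ from $v$ to $t$. If $e$ goes from $v$ to $w$ and $u_1(v)\leq u_1(w)$, then $\alpha_ve\beta_w$ and $\alpha_w\beta_w$ are monotone, with difference $\alpha_v+e-\alpha_w$. Consequently, the differences of monotone walks from $s$ to $t$ generate $\rH_1(G,\Z)$.

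\emph{Step 3.}
Let $\pi,\pi'$ be monotone walks from $s$ to $t$. Their images cross $C$ from left to right, so $|I(\pi)-I(\pi')|<\frac12$ by Step~1. If $\pi(e_2)=\pi'(e_2)$, then $I(\pi)-I(\pi')\in\frac12\Z$ by \eqref{eq:aI} and integrality. Hence $I(\pi)=I(\pi')$ in this case.

If $e_2$ belongs to $G$, then $u_1$ is not constant on it. A monotone walk therefore crosses it at most once, and in a prescribed direction. So $\pi(e_2)$ takes at most two values, and $I(\pi)=\alpha+\beta\,\pi(e_2)$ for some constants $\alpha$ and $\beta$. By Step~2, $I(\gamma)=\beta\,\gamma(e_2)$ for all $\gamma\in\rH_1(G,\Z)$. The claim follows from \eqref{eq:aI}.
\end{proof}

\begin{corollary}\label{cor:K4}
If $x$ is integral, then $\Gamma$ contains no subdivision of $K_4$.
\end{corollary}

\begin{proof}
Number the branch vertices of such a subdivision $1,2,3,4$. Consider the loops $\alpha=(4,2,3,4)$, $\beta=(4,3,1,4)$ and $\gamma=(4,1,2,4)$. Each of $\alpha$, $\beta$, $\gamma$, $\alpha\beta$, $\beta\gamma$, $\gamma\alpha$ and $\alpha\beta\gamma$ is freely homotopic to a simple cycle. Write $\langle\delta\rangle=\ar(\delta)\wedge[\delta]$. Formula \eqref{eq:product} gives
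\[
\langle\alpha\beta\gamma\rangle-\langle\alpha\beta\rangle-\langle\beta\gamma\rangle-\langle\gamma\alpha\rangle+\langle\alpha\rangle+\langle\beta\rangle+\langle\gamma\rangle=[\alpha]\wedge[\beta]\wedge[\gamma]\neq0.
\]
This contradicts Proposition~\ref{prop:small}.
\end{proof}

\subsection{Construction of the involution}
A \emph{reflection} of $\Gamma$ is an isometric involution that acts by $-1$ on $\Lambda$, or equivalently, whose quotient is a tree. For $g\geq2$, the curve $\Gamma$ is hyperelliptic if and only if it has a reflection \cite[Thm.~3.2]{Chan}.

\begin{theorem}\label{thm:reflection}
An Abel--Jacobi map $x$ is integral if and only if $x\circ\iota=-x$ for some reflection $\iota$.
\end{theorem}

\begin{proof}
If $x\circ\iota=-x$, then $\cc(x)=\cc(-x)$. So $x$ is integral by Lemma~\ref{lem:cv} and Proposition~\ref{prop:integral}.

We prove the converse by induction on $g$. For $g=1$, the map $x$ identifies $\Gamma$ with the circle $V/\Lambda$, and the claim is clear.

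Let $g\geq2$. It is enough to find some reflection $\iota$. Indeed, we then have $x\circ\iota=w-x$ for some $w\in V$, and $x-w/2$ is integral by the first paragraph. The areas for $x$ and for $x-w/2$ differ by $w\wedge\lambda$. So $w\wedge\Lambda\subseteq\wedge^2\Lambda$, which forces $w\in\Lambda$.

Take the model of $\Gamma$ in which all valences are at least $3$. A simple graph with this property contains a subdivision of $K_4$ \cite{Dir}. By Corollary~\ref{cor:K4}, the model therefore has a loop at a vertex $p=q$, or two parallel edges $e_1,e_2$ from a vertex $p$ to a vertex $q$. Let $\lambda_0$ be the class of this cycle of one or two edges.

Form $\Gamma'$ by deleting the loop, or by replacing $e_1$ and $e_2$ with a single edge $e$ such that $\ell(e)^{-1}=\ell(e_1)^{-1}+\ell(e_2)^{-1}$. Then $\rH_1(\Gamma',\Z)=\Lambda/\Z\lambda_0$. The projection of $x$ modulo $\R\lambda_0$ induces a harmonic map $x'$ on $\Gamma'$, which is an integral Abel--Jacobi map. The area of our short cycle is $(x(p)+x(q))\wedge\lambda_0$. As it is integral and $\lambda_0$ is primitive, we get
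\begin{equation}\label{eq:pq}
x'(q)=-x'(p).
\end{equation}

Suppose first that $\Gamma'$ has no separating edge. By induction, it has a reflection $\iota'$ with $x'\circ\iota'=-x'$. Since $x'$ is injective, \eqref{eq:pq} gives $\iota'(p)=q$. In the case of a loop, we extend $\iota'$ by reflecting the loop. In the other case, \eqref{eq:pq} shows that $-x'(e)$ is the segment $x'(e)$ traversed backwards. So $\iota'$ reverses $e$, and we extend it by reversing both $e_1$ and $e_2$. Either way, we obtain a reflection of $\Gamma$.

Suppose now that $\Gamma'$ has a separating edge, which must be $e$. Then $\Gamma$ consists of $e_1\cup e_2$ and two graphs $\Gamma_p$ and $\Gamma_q$ of positive genus, attached at $p$ and $q$. Apply the induction hypothesis to the graph $\Gamma_p\vee\Gamma_q$ obtained by contracting $e$. The resulting reflection fixes the wedge point, by \eqref{eq:pq}. It preserves every simple cycle, so it preserves $\Gamma_p$ and $\Gamma_q$.

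It remains to show that $\ell(e_1)=\ell(e_2)$, for then we can extend this reflection by exchanging $e_1$ and $e_2$. The function $f=b_{e_1}(x)$, with values in $\R/\Z$, is constant on $\Gamma_p$ and on $\Gamma_q$. Moreover,
\[
f(q)-f(p)=\frac{\ell(e_1)}{\ell(e_1)+\ell(e_2)}.
\]
Choose a simple cycle $\gamma$ in $\Gamma_p$ and $\psi\in L$ with $\psi([\gamma])=1$. Then $\ar(\gamma)(b_{e_1},\psi)\equiv2f(p)$ modulo $\Z$, so $2f(p)=0$. Likewise $2f(q)=0$. Hence $\ell(e_1)=\ell(e_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trop}]
Combine Proposition~\ref{prop:integral} and Theorem~\ref{thm:reflection}. For the pointed statement, take $x$ with $x(\flat)=0$. A reflection $\iota$ satisfies $x\circ\iota=-x$ if and only if $x(\iota\flat)=0$, that is, if and only if $\iota\flat=\flat$.
\end{proof}

\section{A multiplicative Abel--Jacobi map}\label{sec:mult}

From now on, $K$ is an algebraically closed field, complete for a nontrivial non-archimedean absolute value, and $\val=-\log|\cdot|$. Analytic spaces are those of Berkovich. We refer to \cite{FvdP} for the function theory of curves.

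\subsection{The symbol of an annulus}
Let $A$ be an open annulus with an orientation of its skeleton. A coordinate $t$ on $A$ is \emph{positive} if $\val t$ increases along the skeleton. Every unit on $A$ factors uniquely as
\begin{equation}\label{eq:factor}
u=c\,t^n\,u^+u^-,
\end{equation}
where $c\in K^\times$, and $u^\pm$ is a power series in $t^{\pm1}$ with constant term $1$ such that $|u^\pm-1|<1$ on $A$. The integer $n$ is the \emph{slope} of $u$. The following lemma is essentially contained in \cite{Pal}. We include a proof for the reader's convenience.

\begin{lemma}\label{lem:symbol}
There is a bimultiplicative pairing $\partial_A\colon\mathcal O(A)^\times\times\mathcal O(A)^\times\to K^\times$ with the following properties.
\begin{enumerate}
\item We have $\partial_A(u,-u)=1$, so $\partial_A$ is antisymmetric. The pairing is unchanged by passing to a subannulus, and it is inverted by reversing the orientation.
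\item If $|v-1|\leq\epsilon<1$ on some circle $|t|=\rho$, then $|\partial_A(u,v)-1|\leq\epsilon$.
\item For $u$ as in \eqref{eq:factor} and $v=c't^{n'}v^+v^-$, with $t$ positive,
\[
\partial_A(u,v)=(-1)^{nn'}c^{n'}c'^{-n}\,\partial_A(u^+,v^-)\,\partial_A(v^+,u^-)^{-1}.
\]
Moreover, $\partial_A(u^+,1-a/t)=u^+(a)$ and $\partial_A(1-at^i,1-bt^{-k})=(1-a^{k/d}b^{i/d})^d$, where $d=\gcd(i,k)$, whenever the arguments have the form $u^+$ and $v^-$.
\item If $\psi\colon A'\to A$ is finite of degree $d$ and preserves orientations, then $\partial_{A'}(\psi^*u,\psi^*v)=\partial_A(u,v)^d$. In particular, $\partial_A$ does not depend on the coordinate.
\item Let $U$ be an open subset of a smooth projective curve that is the union of a compact set and finitely many disjoint annuli $A_i$, its ends, oriented outwards. Then $\prod_i\partial_{A_i}(u,v)=1$ for all units $u,v$ on $U$.
\end{enumerate}
\end{lemma}

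\begin{proof}
Fix a positive coordinate and a circle $|t|=\rho$ with $\rho\in|K^\times|$. For rational functions with no zero or pole on this circle, let $\partial(u,v)$ be the product, over $|z|<\rho$, of the tame symbols
\[
(-1)^{\ord_zu\,\ord_zv}\big(u^{\ord_zv}/v^{\ord_zu}\big)(z).
\]
Suppose $|v-1|\leq\epsilon<1$ on the circle. Write $v=v_{\rm in}v_{\rm out}$, where $v_{\rm in}(\infty)=1$ and $v_{\rm in}$ carries the zeros and poles inside the circle. These factors are $v^-$ and $c'v^+$. They are within $\epsilon$ of $1$ on the outer and the inner disc, respectively. By Weil reciprocity, $\partial(t-a,v)$ equals $v_{\rm out}(a)^{-1}$ if $|a|<\rho$, and $v_{\rm in}(a)$ if $|a|>\rho$. This proves (2) for rational functions. So $\partial$ extends to all units by continuity. Properties (1)--(3), and the Steinberg relation $\partial(w,1-w)=1$, pass to the limit.

In (4), both sides are continuous and bimultiplicative, and both satisfy the Steinberg relation and $\partial(u,-u)=1$. They agree when $u$ is constant. The Steinberg relation for $w=(t-a)/(b-a)$ expresses the value on $(t-a,t-b)$ through values with a constant argument. So the two sides agree on rational functions, and hence everywhere.

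For (5), glue a disc to each end of $U$ to obtain a smooth projective curve. Approximate $u$ and $v$ by rational functions on this curve, uniformly on an affinoid that contains the compact set and a circle of each end. Weil reciprocity and (2) give the claim.
\end{proof}

\subsection{The class of a curve}
Let $J^\an=T^\an/\Lambda$ be an abelian variety with totally degenerate reduction. Denote by $M$ and $L$ the character and cocharacter lattices of the torus $T$, and set $V=L\otimes\R$. The valuation $T^\an\to V$ identifies $\Lambda$ with a lattice, and induces $\trop\colon J^\an\to V/\Lambda$.

The group of units of $T$ is $\mathcal U=K^\times\times M$. Let $\cP$ be the group of bimultiplicative maps $\sigma\colon\mathcal U\times\mathcal U\to K^\times$ such that $\sigma(u,-u)=1$ and such that, for some $b\in L$, we have $\sigma(c,u)=c^{\langle b,u\rangle}$ for all $c\in K^\times$. We write $\cP$ additively. Translations give an action of $\Lambda$ on $\cP$, and there is an exact sequence of local systems on $V/\Lambda$:
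\[
0\to\Hom(\wedge^2M,K^\times)\to\cP\to L\to0.
\]
The map $\sigma\mapsto(b,\val\sigma|_{M\times M})$ sends it to the sequence of \S\ref{sec:tori}.

Introduce the torus $T'=\Lambda\otimes\wedge^2L\otimes\Gm$. As in \eqref{eq:LES}, we get a map
\[
j\colon T'(K)\to\rH_1(V/\Lambda,\cP).
\]
Its kernel $\Lambda'$ is the image of a homomorphism from $\wedge^2\Lambda\otimes L$ whose valuation is $\rN$. Since $\rN$ is bijective, \emph{the valuation maps $\Lambda'$ isomorphically onto a lattice}.

Let $f\colon Z\to J$ be a morphism from a smooth projective curve. The map $\trop\circ f$ factors through a skeleton of $Z$. Each oriented edge $e$ of the skeleton corresponds to an annulus $Z_e$, on which $f$ lifts to $T$. This gives a section
\[
\sigma_e=\partial_{Z_e}(f^*\cdot,f^*\cdot)
\]
of $\cP$ along the image of $e$. By Lemma~\ref{lem:symbol}(5), the chain $\sum_e\trop f(e)\otimes\sigma_e$ is a cycle. Its class
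\[
\cc(f)\in\rH_1(V/\Lambda,\cP)
\]
does not depend on the skeleton, because an edge inside a disc has trivial symbol. By Lemma~\ref{lem:symbol}(3), the image of $\sigma_e$ in $P$ is the slope and moment of the tropicalized edge.

A finite morphism $\psi\colon Z'\to Z$ admits compatible skeleta \cite{ABBR}. So Lemma~\ref{lem:symbol}(4) gives $\cc(f\circ\psi)=\deg(\psi)\,\cc(f)$. Therefore $\cc$ extends to a homomorphism on the $1$-cycles of $J$, with $\cc(f_*[Z])=\cc(f)$.

\subsection{Invariance under rational equivalence}

\begin{theorem}\label{thm:invariance}
The map $\cc$ factors through $\CH_1(J)$.
\end{theorem}

We first show that $\cc$ varies analytically in families.

\begin{lemma}\label{lem:analytic}
Let $\cZ\to B$ be a projective family of nodal curves over a smooth projective curve, and let $F\colon\cZ\to J$ be a morphism. Let $\eta\in B^\an$. After replacing $B$ by a finite cover and $\eta$ by a point above it, there are a connected open neighborhood $W$ of $\eta$ and an analytic map $\gamma\colon W\to T'$ such that $\cc(F_*[\cZ_b])-j(\gamma(b))$ is independent of $b\in W(K)$.
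\end{lemma}

\begin{proof}
Consider the fiber of $\cZ$ over a completed algebraic closure of $\mathcal H(\eta)$. Subdivide finely a skeleton of its normalization. In this way, choose finitely many disjoint closed annuli $C_\alpha$ in its smooth locus, with the following property. After removal of the corresponding open annuli, each connected piece $Y_\beta$, together with its adjacent annuli, is mapped by $\trop\circ F$ into a small open ball $D_\beta\subset V/\Lambda$.

If $\eta$ is not a $K$-point, the algebraic closure of $K(B)$ is dense in the field of definition of this fiber. So, in all cases, after a finite base change we may assume that each $C_\alpha$ is defined over $\mathcal H(\eta)$. We may also assume that it has a coordinate $t_\alpha$ which is a rational function on $\cZ$, regular along $C_\alpha$.

The map $\cZ^\an\to B^\an\times\mathbb A^{1,\an}$ given by $t_\alpha$ near $C_\alpha$ is \'etale at the points of $C_\alpha$, with trivial residue extensions. So it is a local isomorphism there \cite[Thm.~3.4.1]{Ber}. It is injective on the compact set $C_\alpha$, hence on a neighborhood of it. Thus, for a small neighborhood $W$ of $\eta$, the annulus $C_\alpha$ extends to a product $W\times\{r_\alpha\leq|t_\alpha|\leq r'_\alpha\}$ inside $\cZ^\an$.

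The complement of the open annuli is topologically proper over $W$. After shrinking $W$, it is a disjoint union of pieces that extend the $Y_\beta$. These pieces, with their adjacent annuli, are still mapped into the $D_\beta$. For $b\in W(K)$, contract the image of each piece of $\cZ_b$ to the center of $D_\beta$. We find that
\[
\cc(F_*[\cZ_b])\quad\text{is represented by}\quad\sum_\alpha\delta_\alpha\otimes\sigma_\alpha(b).
\]
Here $\delta_\alpha$ is a path between two centers, independent of $b$, and $\sigma_\alpha(b)$ is the symbol of the $\alpha$-th annulus of $\cZ_b$. It is computed with a lift of $F$ to $T$ that is fixed over $W$.

Shrink $W$ once more. On the product of $W$ with a circle of $C_\alpha$, each element of a basis of $M$ then pulls back to a uniformly convergent product
\[
c\,t^n\prod_{i\geq1}(1-a_it^i)\prod_{k\geq1}(1-b_kt^{-k}),
\]
with $n$ constant and $c,a_i,b_k$ analytic on $W$. By Lemma~\ref{lem:symbol}(2) and (3), the slope of $\sigma_\alpha(b)$ is constant and its values are analytic in $b$. Fix $b_0\in W(K)$. Then $\sum\delta_\alpha\otimes(\sigma_\alpha(b)-\sigma_\alpha(b_0))$ is a cycle on a fixed graph with coefficients in $\Hom(\wedge^2M,K^\times)$. Its class $\gamma(b)\in T'(K)$ is analytic in $b$.
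\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Let $(Z_s)_{s\in\PP^1}$ be the family of $1$-cycles of $J$ defined by an integral surface in $J\times\PP^1$ that dominates $\PP^1$. We must show that $\cc(Z_s)$ is constant.

Over a finite extension of $K(s)$, the generic cycle is a sum of images of smooth curves with semistable reduction. The maps to $J$ extend to their regular semistable models, because $J$ is an abelian variety. We obtain a finite cover $\pi\colon B\to\PP^1$ and a family $\cZ\to B$ as in Lemma~\ref{lem:analytic}. Specialization of cycles commutes with proper pushforward \cite[\S20.3]{Ful}, so $F_*[\cZ_b]=Z_{\pi(b)}$ for all $b\in B(K)$.

By Lemma~\ref{lem:analytic} and compactness, $\PP^{1,\an}$ is covered by finitely many connected open sets $U$ with the following property. There are a finite flat map $W\to U$, with $W$ smooth and connected, and an analytic map $\gamma\colon W\to T'$ that computes $\cc(Z_s)$ up to a constant. Since $\PP^{1,\an}$ is connected and its $K$-points are dense, we can write
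\[
\cc(Z_s)-\cc(Z_0)=j(\kappa(s)),\qquad\kappa(s)\in T'(K)/\Lambda'.
\]
We normalize each $\gamma$ so that it lifts $\kappa$.

If $W\to U$ has degree $d$, the norm of $\gamma$ is an analytic map $U\to T'$ that lifts $d\kappa$. So for a common multiple $D$ of the degrees, $D\kappa$ has analytic lifts on all the sets $U$. Two lifts differ on an overlap by a locally constant element of the discrete group $\Lambda'$. As $\PP^{1,\an}$ is simply connected, they glue to an analytic map $\PP^{1,\an}\to T'$, which is constant. Hence each $\gamma^D$ takes its values in one coset of $\Lambda'$. So each $\gamma$ is constant, and so is $\kappa$.
\end{proof}

\section{Mumford curves}\label{sec:mumford}

We now prove Theorem~\ref{thm:main}. One implication is clear. For the other, we may extend scalars to the completion $K$ of the ground field, and we assume that $[X_\xi]=[X_\xi^-]$.

\subsection{Equality of the symbols}
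Let $\Gamma$ be the graph obtained from a skeleton of $X$ by contracting the separating edges. We have $J^\an=T^\an/\Lambda$, where both $\Lambda$ and the character lattice $M$ are identified with $\rH_1(\Gamma,\Z)$ \cite{MD}. Let $f\colon X\to J$ be the embedding defined by $\xi$. Then $\trop\circ f$ is the composition of the projection $X^\an\to\Gamma$ with an Abel--Jacobi map $x$ of $\Gamma$ \cite{BR}. In particular, the character given by a cycle $\mu$ has slope $\mu(e)$ along an edge $e$.

By Theorem~\ref{thm:invariance}, we have $\cc(f)=\cc(-f)$. Taking valuations gives $\cc(x)=\cc(-x)$. By Lemma~\ref{lem:cv}, Proposition~\ref{prop:integral} and Theorem~\ref{thm:reflection}, there is a reflection $\iota$ of $\Gamma$ with $x\circ\iota=-x$.

So the curves $Y=X_\xi$ and $Y'=X_\xi^-$ have the same tropicalization. We identify it with $\Gamma$ through the embedding $x$. Choose a model of $\Gamma$ without loops or parallel edges, whose vertex set is stable under $\iota$ and contains the images of the vertices of the skeleton. We take its vertices to have coordinates in $\val(K^\times)$. Above each open edge $e$, the curves $Y$ and $Y'$ are annuli $Y_e$ and $Y'_e$, with symbols $\sigma_e$ and $\sigma'_e$.

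\begin{proposition}\label{prop:equal}
We have $\sigma_e=\sigma'_e$ for every edge $e$.
\end{proposition}

\begin{proof}
The two symbols have the same slope and the same moment. So $\sum_ee\otimes(\sigma_e-\sigma'_e)$ is a cycle on $\Gamma$ with coefficients in $\Hom(\wedge^2M,K^\times)$, and these coefficients have valuation zero. The class of this cycle in $T'(K)$ is sent by $j$ to $\cc(f)-\cc(-f)=0$. It therefore lies in $\Lambda'$. As its valuation is zero, it is trivial. Finally, $x$ induces an isomorphism on $\rH_1$, and a graph has no nonzero $1$-boundaries. So the cycle itself is zero.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
The curves $Y$ and $Y'$ are equal.
\end{proposition}

\begin{proof}
Let $e$ be an oriented edge. Call $t\in M$ \emph{admissible} for $e$ if it is the class of a simple cycle that contains $e$ with its orientation. Such a cycle exists, since $e$ is not separating.

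Lift $Y_e$ and $Y'_e$ to $T$ above the same lift of $e$. An admissible $t$ has slope $1$, so it identifies both with the same annulus. A character $\chi\in M$ restricts to two units on this annulus, which we denote by $\chi$ and $\chi'$. Their ratio does not depend on the lift of $e$.

The units $\chi$ and $\chi'$ have the same slope. Proposition~\ref{prop:equal} gives $\partial(t,\chi)=\partial(t,\chi')$. So by Lemma~\ref{lem:symbol}(3), they have the same constant in \eqref{eq:factor}. Thus
\begin{equation}\label{eq:ratio}
\frac{\chi'}{\chi}=\frac{\chi'^+}{\chi^+}\cdot\frac{\chi'^-}{\chi^-}.
\end{equation}
Let $\delta$ be the supremum, over all $e$, all admissible $t$ and all $\chi$, of the norm of $\chi'/\chi-1$ on the middle circle of the annulus. There are finitely many pairs $(e,t)$, and it suffices to let $\chi$ run through a basis of $M$. So $\delta<1$ by \eqref{eq:ratio}. We show that $\delta=0$.

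Fix $e$, $t$ and $\chi$, and let $w$ be the source of $e$. Lift the open star of $w$ to $V$. Let $U$ and $U'$ be the lifts to $T$ of the parts of $Y$ and $Y'$ above this star. Multiply $t$ by a constant so that $|t|=1$ above $w$. Then $e^{-\ell(e)}<|t|<1$ above $e$. Since $t$ comes from a simple cycle, we have $|t|\geq1$ above every other edge $h$ of the star.

Take $a\in K$ with $e^{-\ell(e)}<|a|<1$. The function $1-a/t$ is a unit on $U$, once the end above $e$ is shortened to $|t|>|a|$. On that end, Lemma~\ref{lem:symbol}(1) and (3) give $\partial(1-a/t,\chi)=\chi^+(a)^{-1}$. So Lemma~\ref{lem:symbol}(5), applied to $U$ and to $U'$, yields
\begin{equation}\label{eq:recip}
\chi^+(a)=\prod_{h\neq e}\partial_{Y_h}(1-a/t,\chi),\qquad\chi'^+(a)=\prod_{h\neq e}\partial_{Y'_h}(1-a/t,\chi).
\end{equation}
The products run over the other edges at $w$, oriented away from $w$.

Identify $Y_h$ with $Y'_h$ by a character that is admissible for $h$. On the middle circle, the two restrictions of $\chi$ have a ratio within $\delta$ of $1$. The same holds for $t$. It then holds for $1-a/t$ too, because $|a/t|<1$ there. By Lemma~\ref{lem:symbol}(2), corresponding factors in \eqref{eq:recip} have a ratio within $\delta$ of $1$. Therefore
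\[
\big|\chi'^+(a)/\chi^+(a)-1\big|\leq\delta\qquad\text{whenever }e^{-\ell(e)}<|a|<1.
\]

The function $\chi'^+/\chi^+-1$ is a power series in $t$ without constant term. So on the middle circle $|t|=e^{-\ell(e)/2}$, it is bounded by $\delta\,e^{-\ell(e)/2}$. Reversing $e$ and replacing $t$ by $t^{-1}$, we get the same bound for $\chi'^-/\chi^--1$. By \eqref{eq:ratio},
\[
\delta\leq\delta\cdot e^{-\ell_{\min}/2},
\]
where $\ell_{\min}>0$ is the smallest edge length. Hence $\delta=0$.

So $Y$ and $Y'$ have an annulus in common. They are irreducible curves, and therefore they coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:rigid}, we have $X_\xi=X_\xi^-$. So for every $p\in X$ there is a $q\in X$ with $[p]+[q]=2\xi$. Thus $h^0(2\xi)\geq2$, and $2\xi$ is a $g^1_2$.
\end{proof}

\section{Further results and questions}\label{sec:further}

\subsection{Orders of torsion}
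Let $X$ be a Mumford curve whose Ceresa cycle is killed by an integer $n$. By Theorem~\ref{thm:invariance}, Lemma~\ref{lem:cv} and the proof of Proposition~\ref{prop:integral}, the class $\vv(x)$ is killed by $n$, and all the areas $\ar(\gamma)$ lie in $\frac1n\wedge^2\Lambda$. This includes the part of $n$ that is a power of the residue characteristic, which the $\ell$-adic comparison of \cite{SS} does not cover.

\subsection{Other reduction types}
Total degeneration enters in \S\ref{sec:mumford} through the characters given by simple cycles. Near each vertex, such a character takes the value $a$ exactly once, and this is what makes \eqref{eq:recip} possible. Our argument gives no information on curves with everywhere good reduction.

\begin{question}
Does Theorem~\ref{thm:main} hold for every curve with a place of bad stable reduction?
\end{question}

Our results also concern rational equivalence only.

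\begin{question}
Can the Ceresa cycle of a nonhyperelliptic Mumford curve be algebraically equivalent to zero?
\end{question}

\appendix

\section{A formula for the Johnson homomorphism}\label{app}

We use the setting of the conjecture in \cite[Appendix~A]{ACM}. Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, and put $H=\rH_1(\Sigma,\Z)$. Let $\beta_1,\dots,\beta_g$ be disjoint simple closed curves whose classes form a basis of a Lagrangian $Y\subset H$. Complete them to a symplectic basis by classes $\alpha_i$. Let $\gamma$ and $\gamma'$ be homologous nonseparating simple closed curves, disjoint from the $\beta_i$.

Each of $\gamma$ and $\gamma'$ separates the planar surface $S$ obtained by cutting along the $\beta_i$. Choose one copy of each $\beta_i$ in $\partial S$. Set $\sgn(\beta_i)=1$ if it lies to the right of $\gamma$ and to the left of $\gamma'$. Set $\sgn(\beta_i)=-1$ in the opposite case, and $\sgn(\beta_i)=0$ otherwise. Since $\gamma$ and $\gamma'$ are homologous, the choice of copy does not matter.

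\begin{proposition}
Up to a universal sign that depends only on conventions, the Johnson homomorphism $\tau$ satisfies
\[
\tau(T_\gamma T_{\gamma'}^{-1})\equiv\sum_i\sgn(\beta_i)\,\alpha_i\wedge\beta_i\wedge\gamma\pmod{\wedge^3Y}.
\]
\end{proposition}

\begin{proof}
Remove a disc that lies to the left of both curves, and take a base point on its boundary. For a mapping class $\phi$ in the Torelli group, the contraction of $\tau(\phi)\in\wedge^3H$ with the class of a loop $y$ is the class of $\phi(y)y^{-1}$ in $\wedge^2H$ \cite{Joh}. An element of $\wedge^3H$ is determined modulo $\wedge^3Y$ by its contractions with the $\beta_i$.

Represent $\beta_i$ by a based loop $y_i$ in $S$ around the chosen copy. The twist $T_\gamma$ acts trivially on the homology of $S$, and it conjugates $y_i$ by a loop in $S$. The class of this loop in $H$ is $\pm\gamma$ if the copy is to the right of $\gamma$, and zero otherwise. Hence $T_\gamma T_{\gamma'}^{-1}$ conjugates $y_i$ by a loop of class $\pm\sgn(\beta_i)\gamma$. The contraction with $\beta_i$ is therefore $\pm\sgn(\beta_i)\,\gamma\wedge\beta_i$, with a sign independent of $i$. The right side of the formula has the same contractions.
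\end{proof}

The ambiguity $\wedge^3Y$ cannot be removed. Replacing $\alpha_1,\alpha_2$ by $\alpha_1+\beta_2,\alpha_2+\beta_1$ changes the right side by $(\sgn(\beta_2)-\sgn(\beta_1))\,\beta_1\wedge\beta_2\wedge\gamma$. The comparison between the Morita class and the tropical Ceresa class in \cite[Appendix~A]{ACM} uses the formula only modulo $\wedge^3Y$, so it no longer depends on a conjecture.

\begin{thebibliography}{ABBR}

\bibitem[ABBR]{ABBR} O.~Amini, M.~Baker, E.~Brugall\'e, J.~Rabinoff, \emph{Lifting harmonic morphisms I}, Res. Math. Sci. 2 (2015).

\bibitem[ACM]{ACM} O.~Amini, D.~Corey, L.~Monin, \emph{Tropical Abel--Jacobi theory}, arXiv:2504.14415.

\bibitem[BF]{BF} M.~Baker, X.~Faber, \emph{Metric properties of the tropical Abel--Jacobi map}, J. Algebraic Combin. 33 (2011).

\bibitem[BR]{BR} M.~Baker, J.~Rabinoff, \emph{The skeleton of the Jacobian, the Jacobian of the skeleton, and lifting meromorphic functions from tropical to algebraic curves}, IMRN (2015).

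\bibitem[Ber]{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[BeR]{BeR} A.~Besser, W.~Raskind, \emph{Toric regulators}, arXiv:1910.06877.

\bibitem[BC]{BC} J.-F.~Boutot, H.~Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura}, Ast\'erisque 196--197 (1991).

\bibitem[Cer]{Cer} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983).

\bibitem[Chan]{Chan} M.~Chan, \emph{Tropical hyperelliptic curves}, arXiv:1110.0273.

\bibitem[CK]{CK} R.~Cheng, E.~Katz, \emph{Combinatorial iterated integrals and the harmonic volume of graphs}, arXiv:1709.01175.

\bibitem[CC]{CC} C.~Contou-Carr\`ere, \emph{Jacobienne locale, groupe de bivecteurs de Witt universel, et symbole mod\'er\'e}, C. R. Acad. Sci. Paris 318 (1994).

\bibitem[CEL]{CEL} D.~Corey, J.~Ellenberg, W.~Li, \emph{The Ceresa class: tropical, topological, and algebraic}, arXiv:2009.10824.

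\bibitem[CL]{CL} D.~Corey, W.~Li, \emph{The Ceresa class and tropical curves of hyperelliptic type}, arXiv:2204.06316.

\bibitem[Dir]{Dir} G.~A.~Dirac, \emph{A property of $4$-chromatic graphs and some remarks on critical graphs}, J. London Math. Soc. 27 (1952).

\bibitem[ELS]{ELS} J.~Ellenberg, A.~Logan, P.~Srinivasan, \emph{Certifying nontriviality of Ceresa classes of curves}, preprint (2024).

\bibitem[FvdP]{FvdP} J.~Fresnel, M.~van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GZ]{GZ} Z.~Gao, S.-W.~Zhang, \emph{Heights and periods of algebraic cycles in families}, preprint (2024).

\bibitem[GR]{GR} E.-U.~Gekeler, M.~Reversat, \emph{Jacobians of Drinfeld modular curves}, J. Reine Angew. Math. 476 (1996).

\bibitem[Joh]{Joh} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. 249 (1980).

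\bibitem[KT]{KT} M.~Kerr, S.~Tayou, \emph{On the torsion locus of the Ceresa normal function}, preprint (2024).

\bibitem[LS]{LS} J.~Laga, A.~Shnidman, \emph{Vanishing criteria for Ceresa cycles}, Compos. Math. (2025).

\bibitem[MD]{MD} Yu.~Manin, V.~Drinfeld, \emph{Periods of $p$-adic Schottky groups}, J. Reine Angew. Math. 262/263 (1973).

\bibitem[P\'al]{Pal} A.~P\'al, \emph{A rigid analytical regulator for the $K_2$ of Mumford curves}, arXiv:0912.3113.

\bibitem[QZ]{QZ} C.~Qiu, W.~Zhang, \emph{Vanishing results in Chow groups for the modified diagonal cycles}, Tunis. J. Math. 6 (2024).

\bibitem[RX]{RX} W.~Raskind, X.~Xarles, \emph{On $p$-adic intermediate Jacobians}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[Rit]{Rit} C.~Ritter, \emph{The Ceresa period from tropical homology}, arXiv:2405.07402.

\bibitem[SS]{SS} A.~Shnidman, N.~Sweeting, \emph{Nonvanishing of modified diagonal classes via semistable reduction}, arXiv:2612.00336.

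\bibitem[Zha]{Zha} I.~Zharkov, \emph{$C$ is not equivalent to $C^-$ in its Jacobian: a tropical point of view}, IMRN (2015).

\end{thebibliography}

\end{document}
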